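\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\CC}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Julia}{\mathcal{J}}
\newcommand{\Fatou}{\mathcal{F}}
\newcommand{\Nbd}{\mathcal{N}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{On the components of disconnected Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Pilgrim and Tan proved that, outside finitely many grand orbits, every Julia component of a hyperbolic rational map is a point or a Jordan curve. We obtain the same conclusion for every rational map whose periodic Julia components containing a critical point are locally connected, and in particular for every map with no such component. Critical points may be recurrent in any way, and parabolic basins and rotation domains are allowed. The condition is also necessary and sufficient for all Julia components to be locally connected. The proof rests on a result valid for all rational maps: every non-trivial continuum in a wandering Julia component has an iterate of definite size. We prove this by combining a hyperbolic area estimate with a count of puzzle pieces.
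\end{abstract}

\tableofcontents

\newpage

\section{Introduction}\label{sec:intro}

A rational map $f$ of degree at least two divides the Riemann sphere $\CC$ into two completely invariant parts. The {\it Fatou set} $\Fatou(f)$ is the largest open set on which the iterates form a normal family, and the {\it Julia set} $\Julia(f)$ is what remains (see \cite{Bea,Mil} for background). A disconnected Julia set has uncountably many connected components, called {\it Julia components}, and $f$ maps each of them onto a Julia component. All but countably many are {\it wandering}, that is, have pairwise distinct iterates. A basic problem is to describe their topology.

C.~McMullen \cite{McM} showed that a periodic Julia component is either a point or a copy of the connected Julia set of another rational map. He also found wandering Jordan curves in the family $z^n+\lambda/z^d$. A.~Garijo and S.~Godillon \cite{GG} placed this family and many later singular perturbations of polynomials in the common framework of McMullen-like mappings. They showed that the Julia components of such a map are points, Jordan curves, and the preimages of one copy of a polynomial Julia set. This agrees with the theorem of K.~Pilgrim and Tan L.~\cite{PT}: for a hyperbolic map, every Julia component is a point or a Jordan curve, except for finitely many periodic components and their preimages. Their work also covers geometrically finite maps.

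Much less is known when there are infinite critical orbits in the Julia set. For polynomials, wandering components are points. This is the Branner--Hubbard conjecture \cite{BH}, proved by Qiu and Yin \cite{QY} and by Kozlovski and van Strien \cite{KS}. Zeng \cite{Zen} recently extended it to those wandering components of a rational map which meet the boundary of a Fatou domain. His theorem does not concern the buried components, which include all the wandering Jordan curves. For cubic rational maps, Cui, Peng and Yang \cite{CPY} proved that a wandering component eventually has at most two complementary components.

There is a companion problem for periodic components. Cui and Peng \cite{CP} showed that the number of cycles of components other than points and Jordan curves is not bounded in terms of the degree. Gao, Xu and Yang \cite{GXY} asked whether one map can have infinitely many periodic components with three or more complementary components. They proved that it cannot if the wandering components containing critical values are non-recurrent.

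Our aim is to prove the theorem of Pilgrim and Tan with no assumption on the critical points lying in wandering components. We assume only that the finitely many periodic Julia components which contain a critical point are locally connected. Our main result says that all Julia components are then locally connected, that every wandering component is a point or eventually a Jordan curve, and that only finitely many periodic components are neither points nor Jordan curves.

The main obstacle is that puzzle pieces around a buried component can be multiply connected. Their degrees are then unbounded even in the absence of critical points. We therefore work with small continua inside the components, and prove for every rational map that such continua must grow if the component is wandering. The analytic tool is hyperbolic area on punctured spheres, introduced by Z.~Ye \cite{Ye} in his proof of Sullivan's theorem. It has since been applied to the area of wandering continua by Lim \cite{Lim}, and to the Kahn--Lyubich Covering Lemma \cite{KL} by Drach \cite{Dra}. Our inequality $s\leqslant C\sqrt{s}$ is in the spirit of that lemma. In place of the enhanced nest used in \cite{KS,QY,Zen}, we use a count of puzzle pieces modelled on the theorem of Morse and Hedlund \cite{MH}.

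The paper is organized as follows. In Section \ref{sec:def} we give the definitions, construct a puzzle, and count the pieces visited by a wandering component. In Section \ref{sec:main} we state the main result, Theorem A, and the growth statement, Theorem B. We prove Theorem B in Subsection \ref{subsec:area} and Theorem A in Subsections \ref{subsec:shrink} to \ref{subsec:end}. Section \ref{sec:examples} contains examples.

\section{Definitions and first properties}\label{sec:def}

\subsection{Exceptional and regular components}

Throughout, $f$ is a rational map of degree $d\geqslant2$ with disconnected Julia set. Diameters are spherical unless stated otherwise. A continuum is {\it non-trivial} if it is not a point, and a {\it hole} of a continuum is a component of its complement.

We use the following standard facts freely (see \cite{Bea,Mil,Why}). Every component of the preimage of a continuum is mapped onto it. A continuum is locally connected if and only if it is a finite union of arbitrarily small continua. Hence local connectivity passes to images and to components of preimages. The holes of a locally connected continuum have locally connected boundaries, and only finitely many of them exceed a given diameter. Finally:
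\begin{itemize}
\item[(S)] if a continuum is disjoint from a Julia component, then some Jordan curve in $\Fatou(f)$ separates them.
\end{itemize}

\begin{thm}[{\cite[Theorem 3.4]{McM}}]\label{ThmMcMullen}
Let $K$ be a non-trivial Julia component of period $p$. There are a rational map $g$ of degree at least two and a quasiconformal map $\varphi:\CC\to\CC$ such that $\varphi(K)=\Julia(g)$ and $\varphi\circ f^p=g\circ\varphi$ on $K$.
\end{thm}

\begin{lem}\label{LemFinite}
Let $K$ be a periodic Julia component. If every critical point in the cycle of $K$ has a finite orbit, then $K$ is locally connected.
\end{lem}

\begin{proof}
Assume that $K$ is non-trivial. The critical points of $g$ in $\Julia(g)$ are the points where $g|_{\Julia(g)}$ is not locally injective. They correspond to critical points of $f^p$, so they have finite orbits. Thus $g$ is geometrically finite, and its connected Julia set is locally connected by \cite{TY}.
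\end{proof}

In each periodic Fatou domain we choose a subdomain as follows. In an attracting domain we take a small Jordan domain around the periodic point. In a parabolic domain we take a small petal which is a right half-plane in a Fatou coordinate. In a Siegel disk or Herman ring we take the whole domain. We make these choices so that their union $\Pi$ satisfies $f(\Pi)\subset\Pi$. Every compact subset of $\Fatou(f)$ lies in $f^{-n}(\Pi)$ for large $n$.

\begin{defn}
A periodic Julia component is exceptional if its cycle contains a critical point or meets $\overline\Pi$. A Julia component is regular if no component in its forward orbit is exceptional.
\end{defn}

There are finitely many exceptional components, and wandering components are regular.

\subsection{A puzzle for the Julia components}

To treat all types of Fatou domains at once, we modify $f$ on a compact subset of $\Fatou(f)$.

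\begin{lem}\label{LemPuzzle}
There are a branched covering $F:\CC\to\CC$ and open neighborhoods $U_0$ and $\Nbd$ of $\Julia(f)$ with the following properties. Write $U_n=F^{-n}(U_0)$, and call the components of $U_n$ the pieces of depth $n$.
\begin{description}
\item[(i)] $F$ and $f$ have the same critical points, and they agree on $\Nbd$ and outside $f^{-1}(\Pi)$.
\item[(ii)] $U_n$ is bounded by finitely many disjoint Jordan curves, and $\overline{U_{n+1}}\subset U_n$.
\item[(iii)] For large $n$, two given Julia components lie in different pieces of depth $n$, and $U_n$ contains no critical point in $\Fatou(f)$.
\item[(iv)] There is a finite subset of $\Julia(f)\cap\overline\Pi$ which meets every piece that meets $\Pi\cap\Nbd$.
\end{description}
\end{lem}

\begin{proof}
In each component of $\Pi$ choose a closed Jordan disk, or a closed essential annulus in a Herman ring. Let $\Gamma$ be their union. For a critical point $c\in\Fatou(f)$, let $z_c$ be the first of the points $f(c),f^2(c),\dots$ that lies in $\Pi$. Choose a homeomorphism $h$ with compact support in $\Pi$ which sends $f(\Gamma)$ and all the $z_c$ into $\inter\Gamma$. Put $F=h\circ f$ and $U_0=\CC\setminus\Gamma$.

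Then $F(\Gamma)\subset\inter\Gamma$ and $F^{-n}(\Pi)=f^{-n}(\Pi)$. Moreover, $\Pi\setminus\inter\Gamma$ contains no critical value of any $F^n$. This gives \textbf{(i)} for small $\Nbd$, \textbf{(ii)}, and the second part of \textbf{(iii)}.

Let $\gamma\subset\Fatou(f)$ be a Jordan curve separating two Julia components. For large $n$ we have $\gamma\subset F^{-n}(\Pi)$. The deformation retraction of $\Pi$ onto $\Gamma$ lifts under $F^n$, so $\gamma$ is homotopic in $\Fatou(f)$ to a closed curve outside $U_n$. That curve still separates the two components, which proves \textbf{(iii)}.

Finally, take thin invariant neighborhoods of the ends of the rotation domains, and the parts of the petals where the Fatou coordinate has large modulus. We obtain finitely many connected sets whose union is forward invariant and misses both $\Gamma$ and the support of $h$. Their closures lie in every $U_n$, and each closure contains a point of $\Julia(f)$. They cover $\Pi\cap\Nbd$ when $\Nbd$ is small, and \textbf{(iv)} follows.
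\end{proof}

Two pieces are nested or disjoint, and $F$ maps each piece of depth $n+1$ properly onto a piece of depth $n$.

\subsection{The pieces visited by a wandering component}

\begin{lem}\label{LemCount}
Let $K$ be a wandering Julia component, and call a piece active if it contains infinitely many of the components $K_j=f^j(K)$. For all large $m$, there are at least $m/3$ active pieces of depth $m$.
\end{lem}

\begin{proof}
Let $Y$ be the set of points lying in active pieces of all depths. Then $F(Y)\subset Y$. Choose $m_0$ so that every critical point in an active piece of depth $m_0$ belongs to $Y$. Let $V_0$ and $V_1$ be the unions of the active pieces of depths $m_0$ and $m_0+1$, and put $V_{k+1}=V_1\cap F^{-1}(V_k)$. So $V_k$ is a union of pieces of depth $m_0+k$.

Take any $j$ such that $K_i\subset V_1$ for all $i\geqslant j$. The set $Y_j=Y\cup\bigcup_{i\geqslant j}K_i$ is forward invariant under $F$, lies in every $V_k$, and contains the critical values of $F|_{V_1}$. Put $Z=Y_j\cup(\CC\setminus V_0)$.

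For $k\geqslant1$, a {\it curve of level $k$} is a component of $\partial V_k$. These curves are pairwise disjoint, and each one splits $Z$ into two parts. Call a curve {\it new} if both parts are nonempty and no curve of lower level splits $Z$ in the same way.

We claim that if $\gamma$ is new of level $k+1\geqslant2$, then $F(\gamma)$ is new of level $k$. Otherwise there are two cases. Either $F(\gamma)$ bounds a disk disjoint from $Z$, or it bounds an annulus disjoint from $Z$ together with a curve of level $l<k$. This disk or annulus lies in $V_0$ and contains no critical value of $F|_{V_1}$. It therefore lifts to a disk in $V_1$ bounded by $\gamma$, or to an annulus in $V_1$ bounded by $\gamma$ and a curve of level $l+1$. The lift misses $Z$, so $\gamma$ is not new. This proves the claim.

By Lemma \ref{LemPuzzle}, any two of the infinitely many components $K_i$, $i\geqslant j$, are separated by some curve. So there are new curves of arbitrarily high level, and hence of every level. In particular, the curves of level at most $k$ split $Z$ in at least $k$ different ways.

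Now $Z$ is covered by $a+b$ connected sets which miss these curves: the $a$ pieces of depth $m_0+k$ that meet $Y_j$, and the $b$ components of $\CC\setminus V_0$. Disjoint Jordan curves split $a+b$ such sets in at most $2(a+b)$ ways. Thus $a\geqslant k/2-b$. For a given $k$ we may take $j$ so large that all these $a$ pieces are active. Since $b$ and $m_0$ are fixed, the lemma follows.
\end{proof}

\section{Structure of the Julia components}\label{sec:main}

\subsection{The local connectivity condition: Theorem A}

\begin{thmA}
Let $f$ be a rational map with disconnected Julia set. All Julia components of $f$ are locally connected if and only if the following condition holds.
\begin{equation}\label{EqStar}
\parbox{0.8\textwidth}{Every periodic Julia component which contains a critical point is locally connected.}\tag{$\star$}
\end{equation}
Moreover, if (\ref{EqStar}) holds, then
\begin{itemize}
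\item every wandering Julia component is a point or is eventually mapped onto a Jordan curve;
\item all but finitely many periodic Julia components are points or Jordan curves.
\end{itemize}
\end{thmA}

The first step of the proof does not use (\ref{EqStar}).

\begin{thmB}
Let $f$ be a rational map with disconnected Julia set. There is $\varepsilon>0$ such that every non-trivial continuum $L$ contained in a regular Julia component, and in particular in a wandering one, satisfies $\diam f^n(L)>\varepsilon$ for some $n\geqslant0$.
\end{thmB}

\begin{rem}
A Julia component which is mapped onto a Jordan curve without passing through a critical point is itself a Jordan curve. So under (\ref{EqStar}), every Julia component outside finitely many grand orbits of components is a point or a Jordan curve.
\end{rem}

\begin{rem}
Condition (\ref{EqStar}) involves at most $2d-2$ components. By Theorem \ref{ThmMcMullen}, it reduces the local connectivity of all the components of a disconnected Julia set to that of finitely many connected Julia sets.
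\end{rem}

\begin{rem}
Theorem A answers the question of Gao, Xu and Yang \cite{GXY} in the negative for all maps satisfying (\ref{EqStar}). We do not settle that question when (\ref{EqStar}) fails, and for such maps we claim only Theorem B.
\end{rem}

\subsection{Hyperbolic area: Proof of Theorem B}\label{subsec:area}

Fix a set $X$ of three points in $\Fatou(f)$, and put
$$X_m=\bigcup_{t=0}^mf^{-t}(X),\qquad S_m=\CC\setminus X_m.$$
Then $S_{m+1}\subset S_m$ and $f(S_{m+1})\subset S_m$. Give $S_m$ its hyperbolic metric of curvature $-1$. We write $\mu_m$ for area, $\diam_m$ for diameter, and $D_m(z,r)$ for open balls in this metric. The next lemma adapts the idea of \cite{Ye} to a finite piece of orbit.

\begin{lem}\label{LemArea}
Let $m\geqslant1$, $T\geqslant2m$, and let $E$ be a Borel set on which $f^T$ is injective. Assume that no point lies in more than $9$ of the sets $E_j=f^j(E)$, $0\leqslant j\leqslant T$. Then $\mu_m(E)$ is bounded by a constant depending only on $d$.
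\end{lem}

\begin{proof}
By the Schwarz lemma, $\mu_{k+1}\geqslant\mu_k$ and $\nu_k=\mu_{k+1}-f^*\mu_k$ is a positive measure. The Gauss--Bonnet formula and $|X_{k+1}|\leqslant d|X_k|+3$ show that its total mass is
$$2\pi(|X_{k+1}|-2)-2\pi d(|X_k|-2)\leqslant\Delta:=2\pi(2d+1).$$
So $\sum_j\nu_k(E_j)\leqslant9\Delta$ for every $k$. For $j<T$, injectivity gives
\begin{equation}\label{EqArea}
\mu_k(E_{j+1})=\mu_{k+1}(E_j)-\nu_k(E_j).
\end{equation}
Using (\ref{EqArea}) with $k=m$, and $\mu_{m+1}\geqslant\mu_m$, we get $\mu_m(E_j)\geqslant\mu_m(E)-9\Delta$ for all $j\leqslant T$. Using it with $k=m-1,\dots,0$, we get
$$\sum_{j=0}^{m-1}\mu_0(E_{j+m})\geqslant\sum_{j=0}^{m-1}\mu_m(E_j)-9m\Delta\geqslant m\big(\mu_m(E)-18\Delta\big).$$
The left-hand side is at most $9\mu_0(S_0)=18\pi$.
\end{proof}

Fix two distinct cycles of period at least $3$. Choose $\varepsilon>0$ less than the distance between them, and with $3\varepsilon<\diam\Julia(f)$. We also take $\varepsilon$ so small that every round disk of radius $4\varepsilon$ centered on $\Julia(f)$ lies in $\Nbd\cap U_0\cap S_0$, and that the disk and its image are each smaller than a hemisphere. A connected set $E$ is {\it $n$-small} if it meets $\Julia(f)$ and $\diam f^t(E)\leqslant3\varepsilon$ for $0\leqslant t\leqslant n$.

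\begin{lem}\label{LemSmall}
Let $E$ be $n$-small.
\begin{description}
\item[(i)] $E$ lies in $U_n\cap S_n$, and every loop in $E$ is null-homotopic in $U_n\cap S_n$.
\item[(ii)] If $\psi:\D\to E$ is a conformal isomorphism with $\psi(0)\in\Julia(f)$, then $\diam\psi(\frac34\D)$ tends to $0$ as $n\to\infty$, uniformly in $\psi$.
\end{description}
\end{lem}

\begin{proof}
For a loop $\gamma$ in a disk of radius $4\varepsilon$, let $\widehat\gamma$ be the union of $\gamma$ and its holes inside that disk. Let $\gamma\subset E$. The set $f(\widehat\gamma)$ lies in a hemisphere and has its boundary in $f(\gamma)$, so it lies in $\widehat{f(\gamma)}$. By induction, $f^t(\widehat\gamma)\subset\Nbd\cap U_0\cap S_0$ for $t\leqslant n$. Hence $\widehat\gamma\subset U_n\cap S_n$. Since $\widehat\gamma$ has connected complement, \textbf{(i)} follows.

By Koebe's theorems, $E$ contains a round disk about $\psi(0)$ of radius comparable to $\diam\psi(\frac34\D)$. A disk of given radius centered on $\Julia(f)$ covers $\Julia(f)$ after a bounded number of iterations. This gives \textbf{(ii)}.
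\end{proof}

Choose $\rho_0\in(0,1)$ so that $\diam D_0(z,\rho_0)\leqslant\varepsilon$ for all $z\in\Julia(f)$. For such $z$, the Schwarz lemma shows that $D_m(z,\rho_0)$ and its first $m$ images have diameter at most $\varepsilon$. By Lemma \ref{LemSmall}, this ball is therefore an embedded hyperbolic disk.

We also need a standard distortion estimate (see \cite{ST}). If $W$ is simply connected and $g:W\to\D$ is proper of degree at most $D$, then the components of $g^{-1}(t\D)$ are simply connected. Their hyperbolic diameters in $W$ are at most a constant $R(t,D)$, which tends to $0$ with $t$.

\begin{proof}[Proof of Theorem B]
Let $L$ be a continuum in a regular component $K$, and assume that all the $L_j=f^j(L)$ have diameter at most $\varepsilon$. We must show that $L$ is a point. We first treat the case where $K$ is wandering. In this proof, $C$ denotes constants depending only on $f$ and the choices made above.

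\step{Step 1: a rarely visited piece.} Let $m$ be large. By Lemmas \ref{LemPuzzle} and \ref{LemCount}, at least $m/4$ active pieces of depth $m$ miss $\Pi\cap\Nbd$. One of them, say $Q$, contains at most $8$ of the components $K_0,\dots,K_{2m-1}$. Let $T\geqslant2m$ be minimal with $K_T\subset Q$. For $0\leqslant j\leqslant T$, let $Q_j$ be the piece of depth $m+T-j$ containing $K_j$.

If $j<j'$ and $Q_j$ meets $Q_{j'}$, then $Q_j\subset Q_{j'}$, and so $K_{T-(j'-j)}\subset Q$. Hence no point lies in more than $9$ of the $Q_j$. In particular, at most $\kappa=9(2d-2)$ of them contain a critical point.

\step{Step 2: pullbacks of balls.} For $z\in L$ and $r\leqslant\rho_0$, let $V_j(r)$ be the component of $f^{-(T-j)}(D_m(f^T(z),r))$ containing $f^j(z)$. The ball $V_T(r)$ lies in $Q\cap\Nbd$, so it misses $\Pi$. Then every $V_j(r)$ misses $\Pi$. It follows that $F=f$ on these sets, and that $V_j(r)\subset Q_j$.

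We claim that there is $\rho>0$, independent of $m$, $T$, $L$ and $z$, such that all the $V_j(3\rho)$ are simply connected and have diameter at most $\varepsilon$.

Suppose that $\rho_i$ has the following property: whenever at most $i$ of the pieces $Q_j,\dots,Q_{T-1}$ contain a critical point, $V_j(\rho_i)$ is simply connected and $f^{T-j}$ has degree at most $d^i$ on it. The radius $\rho_0$ has this property for $i=0$. Each such $V_j(\rho_i)$ omits one of our two cycles. By the distortion estimate, the corresponding sets $V_j(r)$ are uniformly small in the spherical metric when $r$ is small. Choose $\rho_{i+1}<\rho_i$ so that each of them contains at most one critical value for $r=\rho_{i+1}$. Their preimages then have simply connected components, so $\rho_{i+1}$ has the property for $i+1$. One more application of the estimate, with $i=\kappa$, proves the claim.

\step{Step 3: a neighborhood of $L$.} Let $s_j$ be the largest cardinality of a subset of $L_j$ whose points are at mutual distance at least $\rho$ in $S_m$. Since $\Julia(f)$ is compact in $S_m$, the number $s=\max_js_j$ is finite. Replacing $K$ by an iterate does not change the active pieces. So we may assume, before choosing $Q$ and $T$, that $s=s_0$.

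Take a maximal $\rho$-separated set $\{y_i\}$ in $L_T$. Consider all pairs $(W',W)$ where, for some $i$,
\begin{itemize}
\item $W'$ is a component of $f^{-T}(D_m(y_i,\rho))$ which meets $L$;
\item $W$ is the component of $f^{-T}(D_m(y_i,2\rho))$ which contains $W'$.
\end{itemize}
The sets $W'$ cover $L$. By Step 2, each $W$ is simply connected, and $\diam f^j(W)\leqslant\varepsilon$ for $j\leqslant T+m$. So the union $B$ of the sets $W$ is a $(T+m)$-small domain.

By Lemma \ref{LemSmall}, $f^j(B)$ lies in $Q_j$ and its loops are null-homotopic in $Q_j$. If $j<T$ and $Q_j$ contains no critical point, then $F:Q_j\to Q_{j+1}$ is a covering. Whatever its degree, loops in $f^{j+1}(B)$ lift to loops, so $f$ is injective on $f^j(B)$. Hence $f^T$ is at most $d^\kappa$-to-one on $B$.

This has two consequences. First, there are at most $d^\kappa s$ pairs, and each point lies in $W$ for at most $C$ of them, since the balls $D_m(y_i,2\rho)$ have bounded overlap. Second, $B$ is a union of $d^\kappa$ Borel sets to which Lemma \ref{LemArea} applies, so $\mu_m(B)\leqslant C$.

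\step{Step 4: the estimate.} For a pair $(W',W)$, let $\psi:\D\to W$ be conformal with $\psi(0)\in W'$. By the distortion estimate, $\psi^{-1}(W')\subset t\D$ for a fixed $t<1$. So $\diam_mW'\leqslant C$. The density of $\psi^*\mu_m$ is subharmonic, and hence at most $C\mu_m(W)$ on $t\D$. Therefore $(\diam_mW')^2\leqslant C\mu_m(W)$. Summing over the pairs and using the Cauchy--Schwarz inequality,
$$\sum\diam_mW'\leqslant C\sqrt{s\,\mu_m(B)}\leqslant C\sqrt s.$$

If $s\geqslant2$, there are $s$ disjoint balls of radius $\rho/2$ centered on $L$, and $L$ joins the center of each to its boundary. So the sets $W'$ meeting one of these balls have diameters adding up to at least $\rho/2$. By comparing areas, each $W'$ meets at most $C$ of the balls. Hence
$$s\leqslant C\sum\diam_mW'\leqslant C\sqrt s,$$
and $s$ is bounded independently of $m$.

Thus for every large $m$, the original continuum $L$ is covered by a bounded number of balls $D_m(z,\rho)$ with $z\in\Julia(f)$. Their spherical diameters tend to $0$ by Lemma \ref{LemSmall}, so $L$ is a point.

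\step{The eventually periodic case.} We may assume that $K$ is periodic and not exceptional. By Lemma \ref{LemPuzzle}, we can fix $m$ so that the pieces of depth $m$ around the cycle of $K$ contain no critical point and miss $\Pi\cap\Nbd$. Step 2 and the construction of $B$ then apply for every $T$, and $f^T$ is injective on $B$. So $L$ is covered by at most $s$ sets $W'$, where $s$ does not depend on $T$. Their diameters tend to $0$ as $T\to\infty$ by Lemma \ref{LemSmall}, and again $L$ is a point.
\end{proof}

\subsection{Shrinking of pullbacks}\label{subsec:shrink}

For the rest of Section \ref{sec:main} we assume (\ref{EqStar}). Together with Lemma \ref{LemFinite}, it implies that every eventually periodic Julia component is locally connected.

Let $A$ be the union of $\overline\Pi$ and the exceptional components, and put $A_n=f^{-n}(A)$. The sets $A_n$ increase. Each has finitely many components, and these are non-trivial locally connected continua. Every compact subset of $\Fatou(f)$ lies in $\inter A_n$ for large $n$. A regular component misses all the $A_n$, and any other Julia component lies in some $A_n$.

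We need the action of $f$ on holes. A {\it collar} of a simply connected domain $W$ is the complement in $W$ of a closed Jordan disk. Let $G$ be a non-trivial Julia component, or a component of $A_n$ with $n\geqslant1$. In both cases $G$ is a component of $f^{-1}(f(G))$. So for each hole $W$ of $G$ there is a unique hole $\sigma W$ of $f(G)$ such that $f$ maps some collar of $W$ onto a collar of $\sigma W$ as a covering. We have $f(\partial W)=\partial\sigma W$.

Let $e_k(W)$ be the degree of $f^k$ between collars of $W$ and $\sigma^kW$; here $k\leqslant n$ if $G$ is a component of $A_n$. Because of the collar, the component of $f^{-k}(\CC\setminus\sigma^kW)$ containing $G$ lies in $\CC\setminus W$.

\begin{lem}\label{LemDegree}
Let $E_j=\sigma^jW$ for all $j$, or else let $E_j=\CC\setminus\sigma^jW$ for all $j$. Assume that $E_0$ misses $A_k$.
\begin{description}
\item[(i)] For $j\leqslant k$, $E_0$ is a component of $f^{-j}(E_j)$, mapped with degree $e_j(W)$.
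\item[(ii)] For every $p$ there is $k(p)\geqslant p$ such that $e_p(W)\leqslant d^{2d-2}$ if $k\geqslant k(p)$.
\item[(iii)] $e_k(W)\leqslant e(k)$, where $e(k)$ does not depend on $W$ and $e(k)^{1/k}\to1$.
\end{description}
\end{lem}

\begin{proof}
The set $E_0$ contains a component of $f^{-1}(E_1)$. If it met $f^{-1}(\CC\setminus E_1)$, it would contain a component of that set too. Then $f(E_0)=\CC$, which is impossible when $E_0$ misses $A_1$. Induction gives \textbf{(i)}, and shows that $E_j$ misses $A_{k-j}$.

Let $c$ be a critical point outside all the $A_l$. Its Julia component is regular, and so it is not periodic. By (S), some $A_l$ separates $c$ from each of $f(c),\dots,f^p(c)$. If $c\in E_j\cap E_{j+i}$, then the connected set $E_{j+i}$ contains both $c$ and $f^i(c)$. Hence, for $k$ large in terms of $p$, every critical point lies in at most one of $E_0,\dots,E_{p-1}$. The degree of $f$ on $E_j$ is $1$ if $E_j$ contains no critical point. This proves \textbf{(ii)}.

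Applying \textbf{(ii)} repeatedly gives $e_k(W)\leqslant d^{(2d-2)k/p+k(p)}$ for every $p$, and \textbf{(iii)} follows.
\end{proof}

\begin{pro}\label{ProShrink}
There are $\delta>0$ and a sequence $\eta_n\to0$ such that $\diam E\leqslant\eta_n$ for every continuum $E$ with $f^n(E)\cap A=\emptyset$ and $\diam f^n(E)\leqslant\delta$.
\end{pro}

By taking limits, the same holds when $E$ is an arc and only its endpoints may be mapped into $A$.

\begin{proof}
Apply Theorem \ref{ThmMcMullen} to each non-trivial exceptional component. Choose $\varepsilon_1\leqslant\varepsilon$ less than the diameters of the finitely many sets $\varphi^{-1}(\partial U)$, where $U$ is a periodic Fatou domain of one of the maps $g$.

\step{Claim.} For every $\eta>0$ there is $n(\eta)$ such that, for $n\geqslant n(\eta)$, every continuum $E$ which misses $A_n$ and satisfies $\max_{j\leqslant n}\diam f^j(E)\leqslant\varepsilon_1$ has diameter less than $\eta$.

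\medskip
The proposition follows from the claim by an argument familiar for continuum-wise expansive maps \cite{Kat}. Choose $\delta$ so that a continuum has diameter less than $\varepsilon_1$ whenever its image under some $f^j$, $0\leqslant j\leqslant n(\varepsilon_1)$, has diameter at most $\delta$. Let $E$ be as in the statement. If $\max_{j\leqslant n}\diam f^j(E)>\varepsilon_1$, pass to a subcontinuum for which this maximum equals $\varepsilon_1$. It is attained at some $j$ with $n-j>n(\varepsilon_1)$, which contradicts the claim. So the maximum is at most $\varepsilon_1$, and the claim applies to $E$.

Suppose that the claim fails. Then there are continua $E_n$ as in the claim, for arbitrarily large $n$, which converge in the Hausdorff metric to a non-trivial continuum $L$. All iterates of $L$ have diameter at most $\varepsilon_1$. Also $L$ misses every $\inter A_l$, so $L\subset\Julia(f)$. By Theorem B, after applying an iterate of $f$, we may assume that $L$ lies in an exceptional component $K$, of period $p$.

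The $E_n$ miss $K$, and $K$ is locally connected. So along a subsequence they lie in one hole $W$ of $K$. The Riemann map of $W$ extends continuously to $\overline\D$. The preimages of the $E_n$ accumulate on a non-trivial arc of $\partial\D$, which is mapped into $L$. By Sullivan's theorem, some $g^k$ maps the Fatou domain $\varphi(W)$ onto a periodic Fatou domain $U$ of $g$.

If $U$ is attracting or parabolic, its return map is conjugate to a Blaschke product whose Julia set is the whole circle. Then an iterate of $L$ contains $\varphi^{-1}(\partial U)$, contrary to the choice of $\varepsilon_1$.

So $U$ is a Siegel disk. Its boundary is locally connected, and hence is a Jordan curve on which the return map is conjugate to an irrational rotation. This curve is not all of $\Julia(g)$. Therefore the hole $W'=\sigma^{pk}W$, which has boundary $\varphi^{-1}(\partial U)$, equals $\varphi^{-1}(U)$. We will show that some $A_l$ contains a collar of $W'$. This gives a contradiction, because $f^{pk}(E_n)$ lies in that collar for large $n$.

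Assume that no $A_l$ contains a collar of $W'$. Then every $A_l$ misses some collar. Indeed, $\partial W'$ contains no preperiodic point. So if $A_l\cap W'$ accumulates on $\partial W'$, it does so within a Fatou domain $U'\subset W'\cap A_l$ which is eventually mapped to a rotation domain. The domain $U'$ has finitely many boundary components, each contained in $\partial W'$ or disjoint from it. So it contains a collar, contrary to the assumption.

Let $R_l$ be the component of $\CC\setminus A_l$ that contains a collar of $W'$. By (S), $R_l$ lies in any given collar for large $l$. Let $f^q$ be the iterate of $f^p$ corresponding to the return map of $U$. It has degree one on $\partial W'$, so it is injective on a collar. Hence it maps $R_{l+q}$ conformally onto $R_l$ for all large $l$. For one such $l$, all the domains $R_{l+iq}$, $i\geqslant0$, then contain collars of the same positive modulus. This is impossible, since they shrink to $\partial W'$.
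\end{proof}

\subsection{A uniform bound for chains of arcs}

A {\it block of depth $n$} is a set $H=\CC\setminus W$, where $W$ is a hole of a component of $A_n$. A {\it chain} is a finite family of arcs with connected union. Any two points of a chain are joined by an arc that is a concatenation of subarcs of distinct members.

Let $\ell(H)$ be the least number $M$ such that any two points of $H$ lie on a chain in $H$ of at most $M$ arcs of diameter at most $\delta$. Every point of $H$ is joined to $\partial H$ by a spherical geodesic in $H$. Moreover, $\partial H$ lies in one of the finitely many components of $A_n$, which is locally connected and contained in $H$. So $\ell$ is bounded on the blocks of any given depth.

\begin{pro}\label{ProChain}
There is $M_0$ such that $\ell(H)\leqslant M_0$ for all blocks $H$.
\end{pro}

\begin{proof}
Let $a$ be the number of components of $A$. Choose $N_0$ with $\eta_{N_0}\leqslant\delta/2$. By Lemma \ref{LemDegree}, we can choose $N$ with
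\begin{equation}\label{EqN}
\big(324\,d^3Ne(N)\big)^{1/N}\leqslant2^{1/(2N_0)}.
\end{equation}
Let $n$ be a large multiple of $N_0$, to be fixed at the end.

Take a block $H=\CC\setminus W$ of depth greater than $n+N$. Put $H_t=\CC\setminus\sigma^tW$ and $M=\ell(H_n)$. We will prove that
\begin{equation}\label{EqGoal}
\ell(H)\leqslant M/2+C.
\end{equation}
In this proof, $C$ denotes constants which may depend on $N$ and $n$, but not on $H$ or $M$. The proposition follows from (\ref{EqGoal}) by induction on the depth.

\step{Step 1: costs.} Choose $\delta=\delta_0\geqslant\delta_1\geqslant\dots\geqslant\delta_n>0$ so that a continuum has diameter at most $\delta_t$ if its image has diameter at most $\delta_{t+1}$. An arc in $H_t$ is {\it short} if its diameter is at most $\delta_t$. It is {\it long} if $f^{n-t}$ maps it homeomorphically onto an arc which meets $A$ at most at its endpoints and is a concatenation of at most $M$ arcs of diameter at most $\delta$. Both properties pass to subarcs and to lifts.

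Give a short arc the cost $1$, and a long arc the cost
$$w=2^{-n/N_0}M+1.$$
Let $D_t$ be the supremum, over pairs of points of $H_t$, of the least total cost of a chain of short and long arcs in $H_t$ joining them.

A long arc in $H_0$ is a concatenation of at most $w$ arcs of diameter at most $\delta$. Indeed, by Proposition \ref{ProShrink}, each lift under $f^{N_0}$ allows us to merge the subarcs in pairs. Hence $\ell(H)\leqslant D_0$.

Next, join two points of $H_n$ by a concatenation of at most $M$ arcs of diameter at most $\delta$. Follow this arc. Whenever it meets a component of $A$, replace the part up to its last point in that component by a chain of short arcs in the component. That component lies in $H_n$, and at most $C$ short arcs are needed. At most $a+1$ long arcs remain. Thus
\begin{equation}\label{EqEnds}
\ell(H)\leqslant D_0\qquad\text{and}\qquad D_n\leqslant(a+1)w+C.
\end{equation}

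\step{Step 2: a general estimate.} We show that, for $k\geqslant1$ and $t+k\leqslant n$,
\begin{equation}\label{EqGeneral}
D_t\leqslant9dk\,e\,D_{t+k}+C,\qquad\text{where }e=e_k(\sigma^tW).
\end{equation}
The map $f^k$ has fewer than $2dk$ critical values. Start from a point of $H_{t+k}$, and attach the critical values lying in $H_{t+k}$ one at a time, stopping each new arc when it first meets the previous ones. This gives a tree $\Theta\subset H_{t+k}$ with at most $4dk$ edges, each of cost at most $D_{t+k}$.

Let $O$ be the union of $H_{t+k}$ and a thin collar of its complement. The annulus $O\setminus\Theta$ contains no critical value of $f^k$. Let $R$ be the component of its preimage that contains a collar of $\sigma^tW$. It is an annulus covering $O\setminus\Theta$ with degree $e$. Since each edge has two sides, the boundary component $\Theta'$ of $R$ over $\Theta$ is a connected union of at most $8dke$ lifts of edges. It lies in $H_t$.

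Given $z\in\partial H_t$, join $f^k(z)$ to $\Theta$ in $H_{t+k}$ at cost at most $D_{t+k}$, stopping at the first point of $\Theta$. The lift starting at $z$ lies in $H_t$ and ends on $\Theta'$. Finally, every point of $H_t$ is joined to $\partial H_t$ by a geodesic of cost at most $C$. This proves (\ref{EqGeneral}).

\step{Step 3: safe blocks.} Call a block of depth greater than $N$ {\it thick} if both it and its complement meet $A_N$. Let $B'$ consist of one point from each component of $A_N$, and put $B=B'\cup f^{-1}(B')$. The {\it trace} of a thick block is its intersection with $B$. Both a thick block and its complement contain points of $B'$.

Two thick blocks $H',H''$ with the same trace are nested. To see this, assume that the depth $n''$ of $H''$ is at least that of $H'$. Let $P$ be the component of $\CC\setminus A_{n''}$ containing a collar of $\CC\setminus H''$. Then $H''$ is a component of $\CC\setminus P$, and $P$ misses $\partial H'$. If $P$ lies outside $H'$, then $H'\subset H''$, because the two blocks meet. If $P\subset H'$, then $\CC\setminus H'$ lies in a component of $\CC\setminus P$. That component contains a point of $B\setminus H''$, so $H''\subset H'$.

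Let $E_S$ be the intersection of all thick blocks with trace $S$. We claim that either $E_S$ is path connected, or $\partial E_S$ lies in a wandering Julia component.

If there is a smallest such block, we are in the first case. Otherwise $E_S$ is the intersection of a strictly decreasing sequence of blocks $H^i$. Only finitely many blocks of each depth have trace $S$, so the depths tend to infinity. A subsequence of the continua $\partial H^i$ therefore converges to a continuum in some Julia component $Z$, and this continuum contains $\partial E_S$. For large $i$, the component $Z$ is contained in $H^i$ or disjoint from it, whether $Z$ is regular or not. Hence $\partial E_S\subset Z\subset E_S$. If $Z$ is eventually periodic, it is locally connected, and so $E_S$ is path connected. This proves the claim.

If $E_S$ is path connected, call all thick blocks with trace $S$ {\it safe}. Otherwise, choose a neighborhood $\mathcal U$ of $Z$ which is disjoint from its first $n$ images. Choose a thick block $H_S$ with trace $S$ such that $H_S\setminus\inter E_S\subset\mathcal U$, and call a thick block with trace $S$ {\it safe} if it contains $H_S$. The remaining thick blocks with trace $S$ have their boundary in $\mathcal U$. Since $f(\partial H_t)=\partial H_{t+1}$, at most $2^{|B|}$ of the blocks $H_0,\dots,H_n$ are thick and not safe.

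In a safe block, the points of the trace are joined by paths that depend only on $S$ and $n$. So they are joined at cost at most $C$. We deduce that
\begin{equation}\label{EqSafe}
D_t\leqslant2D_u+C\qquad\text{if $H_t,\dots,H_{u-1}$ are safe and $H_u$ is thick.}
\end{equation}
Indeed, choose $b_i\in B'\cap H_i$ for $t\leqslant i\leqslant u$. Let $R_i$ be the supremum of the least costs of joining points of $H_i$ to $b_i$. From a point of $H_i$, with $i<u$, go along a geodesic to a point $z\in\partial H_i$. Then follow a lift of an arc from $f(z)$ to $b_{i+1}$. This lift ends in the trace of $H_i$, from which we reach $b_i$ at cost at most $C$. So $R_i\leqslant R_{i+1}+C$, and (\ref{EqSafe}) follows.

\step{Step 4: conclusion.} Divide $[0,n]$ into intervals, from left to right. Having reached $t$, we proceed as follows.
\begin{enumerate}
\item If $H_t$ is not thick and $t+N\leqslant n$, go to $t+N$. By (\ref{EqGeneral}) and Lemma \ref{LemDegree}, the multiplicative factor is at most $9dNe(N)$.
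\item If $H_t$ is safe and $H_{t+1}$ is thick, go to the largest $u\leqslant n$ allowed in (\ref{EqSafe}). The factor is $2$.
\item Otherwise go to $t+1$. By (\ref{EqGeneral}), the factor is at most $9d^2$.
\end{enumerate}
There are at most $n/N$ intervals of the first kind. An interval of the third kind either starts at a thick block which is not safe, or precedes an interval of the first kind, or lies in $[n-N,n]$. So there are at most $n/N+2^{|B|}+N$ of them. No two intervals of the second kind are adjacent. By (\ref{EqN}), the product of all the factors is at most
$$c_N\big(324\,d^3Ne(N)\big)^{n/N}\leqslant c_N\,2^{n/(2N_0)},$$
where $c_N$ does not depend on $n$. With (\ref{EqEnds}), this gives
$$\ell(H)\leqslant(a+1)\,c_N\,2^{-n/(2N_0)}M+C.$$
For $n$ large enough, this is (\ref{EqGoal}).
\end{proof}

\subsection{Points and Jordan curves: Proof of Theorem A}\label{subsec:end}

\begin{lem}\label{LemRegular}
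The following statements hold uniformly over all non-trivial regular components $K$ and all holes $W$ of $K$.
\begin{description}
\item[(i)] Any two points of $W$ are joined by an arc in $W$ which is a concatenation of at most $M_0$ arcs of diameter at most $\delta$.
\item[(ii)] If $W$ misses $A_k$, then $\diam W\to0$ as $k\to\infty$.
\item[(iii)] For every $r>0$ there is $M(r)$ such that $K$ is a union of at most $M(r)$ continua of diameter at most $r$.
\item[(iv)] If $W$ contains $A_k$, then $\diam K\to0$ as $k\to\infty$.
\end{description}
\end{lem}

\begin{proof}
\textbf{(i)} Join the two points by a path in $W$. By (S), some component of some $A_n$ separates this path from $K$. The complement of its hole containing $K$ is a block, which contains the path and lies in $W$. Now apply Proposition \ref{ProChain}.

\textbf{(ii)} Let $k\geqslant k(p)$. By Lemma \ref{LemDegree}, $f^p:W\to\sigma^pW$ is proper of degree at most $d^{2d-2}$, and $\sigma^pW$ misses $A$. Fix a point of $\sigma^pW$. By \textbf{(i)} and Proposition \ref{ProShrink}, every point of $W$ is within $M_0\eta_p$ of one of its preimages in $W$. Since $W$ is connected, $\diam W\leqslant2d^{2d-2}M_0\eta_p$.

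\textbf{(iii)} Put $\rho=r/16$, which we may assume small. By \textbf{(ii)}, choose $k_1$ so that holes missing $A_{k_1}$ have diameter at most $\delta$. Choose $k$ with $M_0\eta_k<\rho$, and write $A_{k+k_1}$ as a union of $q$ continua of diameter less than $\rho$.

Let $W$ be a hole of $K$ with $\diam\partial W\geqslant\rho$. Proposition \ref{ProShrink}, applied to $\partial W$, shows that $\sigma^kW$ meets $A_{k_1}$. If $z\in W$ is close enough to $\partial W$, then $f^k(z)\in\sigma^kW$. Join $f^k(z)$ to $A_{k_1}$ as in \textbf{(i)}, stop at the first point of $A_{k_1}$, and lift. This joins $z$ to $A_{k+k_1}$ by an arc which misses $K$ and has diameter less than $\rho$.

Fix a point $x$, and let $R$ be the closed round annulus about $x$ with radii $2\rho$ and $8\rho$. Consider the components of the intersection of $K$ with the closed disk of radius $8\rho$ about $x$. Suppose that $s\geqslant2$ of them meet the disk of radius $2\rho$. Each contains a continuum crossing $R$, and these continua lie in distinct components of $K\cap R$. Between consecutive ones there is therefore an arc which crosses $R$ and misses $K$. So at least $s$ components of $R\setminus K$ cross $R$.

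Each of these components lies in a hole $W$ with $\diam\partial W\geqslant\rho$, because both $W$ and $K$ cross $R$. It also contains points of the circle of radius $5\rho$ arbitrarily close to $K$. By the construction above, it contains one of our $q$ continua. Hence $s\leqslant q$. Covering the sphere by finitely many disks of radius $2\rho$, we obtain \textbf{(iii)}.

\textbf{(iv)} Let $k\geqslant k(p)$. By Lemma \ref{LemDegree}, $f^p$ is at most $d^{2d-2}$-to-one on $\CC\setminus W$. Pull back the $M(\delta)$ continua covering $f^p(K)$. Then $K$ is a union of at most $d^{2d-2}M(\delta)$ continua of diameter at most $\eta_p$, and \textbf{(iv)} follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
Condition (\ref{EqStar}) is clearly necessary for local connectivity. If it holds, the regular components are locally connected by Lemma \ref{LemRegular} \textbf{(iii)}. The others are eventually periodic, so they are locally connected as well.

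For the remaining statements we choose some constants. By Proposition \ref{ProShrink}, there is $r_0>0$ such that a regular component of diameter greater than $\varepsilon$ has no iterate of diameter at most $r_0$. By Lemma \ref{LemRegular} \textbf{(iv)}, there is $k$ such that every regular component of diameter greater than $r_0$ has at least two holes meeting $A_k$. By Lemma \ref{LemRegular} \textbf{(ii)}, there is $k'>k$ such that, if a hole $W$ of a regular component misses $A_{k'}$, then $f(W)$ has smaller diameter than every component of $A_k$.

Three given continua lie in three different holes of at most one Julia component. So the family $\mathcal B$ of regular components with at least three holes meeting $A_{k'}$ is finite.

\step{Claim.} Let $K$ be a regular component. Assume that every $K_j=f^j(K)$, $j\geqslant0$, has diameter greater than $r_0$, contains no critical point, and is not in $\mathcal B$. Then $K$ is a Jordan curve.

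\medskip
Each $K_j$ has exactly two holes meeting $A_k$, and any other hole $W$ misses $A_{k'}$. For such a hole, $f(W)$ is a hole of $K_{j+1}$ by Lemma \ref{LemDegree}. It is too small to contain a component of $A_k$, so it misses $A_k$. By induction, no iterate of $W$ meets $A$. This is impossible, since $W$ contains points of $\Fatou(f)$. Hence $K_j$ has exactly two holes.

Since $K_j$ is locally connected and nowhere dense, it contains exactly one Jordan curve $\gamma_j$. The map $f:K_j\to K_{j+1}$ is a covering, so the preimage of $\gamma_{j+1}$ in $K_j$ is $\gamma_j$.

Suppose that $K\neq\gamma_0$, and take an arc $\alpha\subset K\setminus\gamma_0$. The map $f^j$ is locally injective on $\alpha$, and its image lies in $K_j\setminus\gamma_j$, which contains no Jordan curve. So $f^j$ is injective on $\alpha$.

A continuum in $K_j$ containing two points of the arc $f^j(\alpha)$ contains the subarc between them. Otherwise, local connectivity would give a Jordan curve in $K_j$ through an omitted point of that subarc. By Lemma \ref{LemRegular} \textbf{(iii)}, $f^j(\alpha)$ is therefore a union of at most $M(\delta)$ subarcs of diameter at most $\delta$. Hence $\diam\alpha\leqslant M(\delta)\eta_j$ for all $j$, which is absurd. This proves the claim.

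If $K$ is a non-trivial wandering component, Theorem B gives an iterate of diameter greater than $\varepsilon$. The claim then applies to $f^j(K)$ for all large $j$.

If $K$ is a non-trivial periodic component which is not exceptional, Theorem B shows in the same way that all members of its cycle have diameter greater than $r_0$. The claim applies unless this cycle meets $\mathcal B$. Only finitely many cycles are exceptional or meet $\mathcal B$, and the proof is complete.
\end{proof}

\section{Examples}\label{sec:examples}

In this section we give classes of maps for which (\ref{EqStar}) can be checked. The first follows at once from Lemma \ref{LemFinite}.

\begin{pro}\label{ProFinite}
Let $f$ have disconnected Julia set. Assume that every critical point which lies in a periodic Julia component has a finite orbit. Then the conclusions of Theorem A hold.
\end{pro}

This class contains the geometrically finite maps of \cite{PT}, and so the McMullen-like mappings of \cite{GG}. It also contains every map with no critical point in a periodic Julia component. That hypothesis is the analogue for rational maps of the one in the Branner--Hubbard conjecture.

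Condition (\ref{EqStar}) also allows recurrence inside the periodic components. It is enough that the maps $g$ of Theorem \ref{ThmMcMullen} have locally connected Julia sets. For instance, $g$ may be a quadratic polynomial with a fixed Siegel disk of bounded type \cite{Pet}.

Our last example concerns families with one free critical point. Such families arise as singular perturbations; see for instance the maps $z^3(z-a)/(1-\overline az)+\lambda/z^2$ studied in \cite{Can}. A typical map in the bifurcation locus has a recurrent critical point in a wandering component, so the results of \cite{PT} and the finiteness theorem of \cite{GXY} do not apply to it.

\begin{pro}
Let $(f_\lambda)_{\lambda\in\D}$ be a holomorphic family of rational maps with disconnected Julia sets and holomorphically marked critical points. Assume that, for every $\lambda$, all critical points except one, $c(\lambda)$, converge to attracting cycles. Then, for $\lambda$ in a residual subset of the bifurcation locus, $c(\lambda)$ lies in a wandering Julia component, its orbit is dense in $\Julia(f_\lambda)$, and the conclusions of Theorem A hold.
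\end{pro}

\begin{proof}
We use the usual Baire argument. Fix an open set $O\subset\CC$, and let $\lambda_0$ be a bifurcation parameter such that $\Julia(f_{\lambda_0})$ meets $O$. Follow three repelling periodic points in $O$ holomorphically. By Montel's theorem, there are bifurcation parameters arbitrarily close to $\lambda_0$ for which $c(\lambda)$ lands on one of them. The orbit of $c(\lambda)$ meets $O$ for all parameters near these. So on an open dense subset of the bifurcation locus, either $\Julia(f_\lambda)$ misses $O$ or the orbit of $c(\lambda)$ meets $O$.

Letting $O$ run through a countable basis, we obtain a residual set on which the closure of this orbit contains $\Julia(f_\lambda)$. Such an orbit cannot lie in the Fatou set, nor in finitely many Julia components. Hence $c(\lambda)$ lies in a wandering component, and Proposition \ref{ProFinite} applies.
\end{proof}

\end{document}
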